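\documentclass[12pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{times}
\usepackage{geometry}

\def \RR {\mathbb R}
\def \EE {\mathbb E}
\def \eps {\varepsilon}
\def \vphi {\varphi}
\def \cC {\mathcal C}
\def \Id {\mathrm{Id}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Martingales and the waists of convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that if $K \subseteq \RR^n$ is an isotropic convex body of volume one, then any continuous map $f: K \to \RR^\ell$ has a fiber of $(n-\ell)$-dimensional volume at least $(c/\sqrt{\min\{\ell, \log(en/\ell)\}})^{\ell}$. For fixed $\ell$ this bound is independent of the dimension. The estimate $c^\ell$, which Klartag asked about, is obtained for simplices, $\ell_p$-balls, $\psi_2$-bodies and log-concave product measures. The case of product measures implies that the constant in B\'ar\'any's first selection lemma, and in Gromov's topological version of it, decays only exponentially with the dimension. The proofs rest on a Borsuk-Ulam theorem for martingales.
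\end{abstract}

\section{Introduction}

A waist inequality asserts that every continuous map from a given space to $\RR^\ell$ has a large fiber. The model is Gromov's theorem \cite{Gr} on the Gaussian measure in $\RR^n$: some fiber has neighborhoods at least as heavy as those of a linear subspace of codimension $\ell$. Klartag \cite{K} brought this circle of ideas to convex bodies. He proved that any convex body in $\RR^n$ of volume one has a linear image $K$ of volume one such that every continuous $f: K \to \RR^\ell$ has a fiber with
\begin{equation}
Vol^*_{n-\ell}(f^{-1}(t)) \geq c^{n-\ell}. \label{eq_old}
\end{equation}
Here $c > 0$ is a universal constant, $B^n$ is the closed Euclidean unit ball, $\beta_\ell = Vol_\ell(B^\ell)$, and
$$ Vol^*_{n-\ell}(A) = \liminf_{r \to 0^+} \frac{Vol_n(A + rB^n)}{\beta_\ell \, r^\ell} $$
is the lower Minkowski volume. The bound (\ref{eq_old}) is effective when the fibers have low dimension. Klartag raised the question of whether $c^{n-\ell}$ may be replaced by $c^\ell$, and noted that this would imply both the slicing conjecture and the Kannan-Lov\'asz-Simonovits (KLS) conjecture.

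\medskip These two conjectures are now theorems. Slicing was proven by Klartag and Lehec \cite{KL}, using a bound of Guan. KLS was proven by Bizeul, Klartag and Lehec \cite{BKL}, using a criterion of Song and Zhang; see also Balasubramanian and Kasiviswanathan \cite{BK}. Together they settle the case $\ell = 1$ of the question. For $\ell \geq 2$, sharp results are known for the cube \cite{K} and for balls, boxes, ellipsoids and Gaussian measures \cite{AHK, AK1, AK2}. For a general body and small $\ell \geq 2$, the best bound that we can extract from earlier work is $(c \sqrt{\ell/n})^\ell$. It follows by applying \cite[Theorem 1.2]{K} to the intersection of an isotropic body with $C\sqrt{n} B^n$.

\medskip Recall that a convex body is {\it isotropic} if the uniform probability measure on it is centered and has a scalar covariance matrix. Every convex body has a volume-preserving affine image which is isotropic.

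\begin{theorem} \label{thm_main}
Let $K \subseteq \RR^n$ be an isotropic convex body of volume one, let $1 \leq \ell \leq n$ and let $f: K \to \RR^\ell$ be continuous. Then there exists $t \in \RR^\ell$ with
$$ Vol^*_{n-\ell}(f^{-1}(t)) \geq \max \left\{ \left( \frac{c}{\sqrt{\min \{ \ell, \log (en/\ell) \}}} \right)^{\ell}, \ c^{n-\ell} \right\}, $$
where $c > 0$ is a universal constant.
\end{theorem}

The new term is the first one. It is dimension-free for fixed $\ell$, and it is always within a factor $(C \log (en))^{\ell/2}$ of $c^\ell$. Theorem \ref{thm_main} follows from a result on the neighborhoods of fibers. For a probability measure $\mu$ on $\RR^n$, let $C_P(\mu)$ and $C_{LS}(\mu)$ be the best constants, possibly infinite, in the inequalities
$$ Var_\mu(g) \leq C_P(\mu) \int |\nabla g|^2 d\mu, \qquad Ent_\mu(g^2) \leq 2 C_{LS}(\mu) \int |\nabla g|^2 d\mu. $$

\begin{theorem} \label{thm_measure}
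Let $\mu$ be a probability measure on $\RR^n$ with a log-concave density, let $1 \leq \ell \leq n$, and set
$$ \sigma^2 = \min \left\{ \ell \cdot C_P(\mu), \ \log (en/\ell) \cdot C_P(\mu), \ C_{LS}(\mu) \right\}. $$
Then for any continuous $f: \RR^n \to \RR^\ell$ there exists $t \in \RR^\ell$ such that
\begin{equation}
\mu \left( f^{-1}(t) + r B^n \right) \geq \left( \frac{c \, r}{\sigma \sqrt{\ell}} \right)^\ell \qquad \text{for all} \ 0 < r \leq \sigma \sqrt{\ell}. \label{eq_waist}
\end{equation}
\end{theorem}

Thus, under log-concavity, the spectral gap controls the waists in every codimension. The proof of Theorem \ref{thm_measure} uses neither slicing nor KLS. The product of exponential measures satisfies no log-Sobolev inequality, and it requires a further argument.

\begin{theorem} \label{thm_product}
Let $\mu$ be a product of $n$ log-concave probability densities on the line, each of variance at most one. Then the conclusion of Theorem \ref{thm_measure} holds with $\sigma = 1$, for all $1 \leq \ell \leq n$.
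\end{theorem}

The Gaussian measure and linear maps show that this is sharp up to the value of $c$. We obtain an affirmative answer to Klartag's question for the following bodies. The $\psi_2$-constant of a centered body $K$ is the least $A$ such that $\| g \|_q \leq A \sqrt{q} \| g \|_1$ for all linear functionals $g$ and all $q > 1$, the norms being taken with respect to the uniform probability measure on $K$.

\begin{corollary} \label{cor_bodies}
Let $K \subseteq \RR^n$ be an isotropic convex body of volume one, let $1 \leq \ell \leq n$ and let $f: K \to \RR^\ell$ be continuous.
\begin{enumerate}
\item[(i)] If $K$ has $\psi_2$-constant $A$, then some fiber satisfies $Vol^*_{n-\ell}(f^{-1}(t)) \geq (c/A)^\ell$.
\item[(ii)] If $K$ is a regular simplex, or a dilate of the unit ball of $\ell_p^n$ with $1 \leq p \leq \infty$, then some fiber satisfies $Vol^*_{n-\ell}(f^{-1}(t)) \geq c^\ell$.
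\end{enumerate}
\end{corollary}

We do not know how to prove the bound $c^\ell$ for all convex bodies, and the question remains open in that generality. It seems to be substantial even for product measures, since Theorem \ref{thm_product} has the following consequence in discrete geometry. Write $\Delta^{N-1}$ for the simplex with $N$ vertices.

\begin{theorem}[``first selection lemma''] \label{thm_selection}
For any $N \geq d+1 \geq 2$ and any continuous map $F: \Delta^{N-1} \to \RR^d$, there is a point that lies in the images of at least $c^d \binom{N}{d+1}$ of the $d$-dimensional faces. Here $c > 0$ is a universal constant.
\end{theorem}

For affine $F$, B\'ar\'any \cite{Bar} proved such a statement with a proportion of about $(d+1)^{-d}$. Gromov \cite{Gr2} treated continuous maps and obtained the asymptotic proportion $2d/((d+1)(d+1)!)$; see \cite{Kar, KMS, MW} for simplifications and refinements. All of these bounds are $e^{-\Theta(d \log d)}$. Bukh, Matou\v{s}ek and Nivasch \cite{BMN} showed that, asymptotically in $N$, the proportion cannot exceed $(d+1)!/(d+1)^{d+1}$, even for affine maps. Hence the optimal constant is $e^{-\Theta(d)}$ in both the affine and the topological problem.

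\medskip Our method is as follows. We retain the Borsuk-Ulam theorem for binary trees from \cite{Gr, K, Mem}, but we do not use it to cut space into convex pieces. In Section \ref{sec_BU} it produces a martingale, which is a Brownian motion deprived of $\ell$ directions at each instant, and on which a given continuous functional is constant. In Section \ref{sec_langevin} this martingale drives the Langevin equation of $\mu$, so that the solution terminates inside a single fiber. Sections \ref{sec_poincare} and \ref{sec_product} show that the missing noise cannot confine the solution to a small set. Convex bodies are treated in Section \ref{sec_bodies}, and Theorem \ref{thm_selection} is proven in Section \ref{sec_selection}.

\medskip Martingales with degenerate noise that end on a prescribed set appear in the representation of mean curvature flow by Soner and Touzi \cite{ST}, and in Klartag's work on complex-analytic sets \cite{K2}. A related deterministic game is due to Kohn and Serfaty \cite{KS}. Lemma \ref{lem_monotone} below is modeled on Huisken's monotonicity formula \cite{Hui}. Its role resembles that of convexity in E.~Milman's passage from concentration to isoperimetry \cite{EM}.

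\medskip The letters $c, C, c_1, C_1, \ldots$ denote positive universal constants whose values may change from line to line. For matrices, $\| \cdot \|$ is the Hilbert-Schmidt norm. We write $d(y, A)$ for the Euclidean distance from a point to a set, and $\supp X$ for the support of the law of a random vector $X$.

\section{A Borsuk-Ulam theorem for martingales}
\label{sec_BU}

Let $\cC_T^m$ be the space of continuous paths $w: [0,T] \to \RR^m$ with $w_0 = 0$, under the supremum norm. A continuous martingale $(M_s)_{0 \leq s \leq T}$ in $\RR^m$ with $M_0 = 0$ is called {\it $\ell$-deficient} if its quadratic variation satisfies
$$ d\langle M \rangle_s = (\Id - Q_s) \, ds, \qquad 0 \leq Q_s \leq \Id, \qquad \Tr Q_s \leq \ell, $$
for a progressively measurable process $Q$ of symmetric matrices. The filtered probability space is arbitrary. Any subset of the coordinates of $M$ is again $\ell$-deficient.

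\begin{theorem} \label{thm_BU}
For any continuous $F: \cC_T^m \to \RR^\ell$ there exists an $\ell$-deficient martingale $M$ such that $F(M)$ is almost surely constant.
\end{theorem}

The topological input is the next lemma. It is contained in the proof of Gromov's convex partition theorem \cite[Theorem 3.1]{K}, and we recall the argument. Consider the rooted binary tree of depth $N$. A {\it labelling} assigns a vector $x(v)$ to each node $v$ other than the root, with opposite vectors at siblings.

\begin{lemma} \label{lem_tree}
Let $\phi: (S^\ell)^N \to \RR^\ell$ be continuous. Then there is a labelling by points of $S^\ell$ such that $\phi(x(v_1), \ldots, x(v_N))$ is the same for all paths $v_1, \ldots, v_N$ leading from the root to a leaf.
\end{lemma}

\begin{proof}
We use \cite[Theorem 2.1]{K}. Let a finite group act smoothly and freely on a compact, connected manifold $X$, and by linear isometries on a Euclidean space $Y$ of the same dimension. Suppose that some smooth equivariant map $X \to Y$ has $0$ as a regular value and a single orbit as its zero set. Then every continuous equivariant map $X \to Y$ has a zero.

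Let $X \cong (S^\ell)^{2^N-1}$ and $Y \cong (\RR^\ell)^{2^N - 1}$ be the spaces of labellings by points of $S^\ell$ and of $\RR^\ell$. The automorphism group of the tree has order $2^{2^N-1}$ and acts on both. The action on $X$ is free, because a non-trivial automorphism exchanges some pair of siblings. Deleting the last coordinate of every label is an equivariant map with $2^{2^N - 1}$ zeros. They are all regular, and they form one orbit.

For $x \in X$, let $m_x(v)$ be the average of $\phi(x(v_1), \ldots, x(v_N))$ over the paths through $v$. Subtracting from $m_x(v)$ the value of $m_x$ at the parent of $v$ defines a continuous equivariant map $X \to Y$. At a zero of this map, $m_x$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_BU}]
If $m \leq \ell$ we take $M = 0$. Otherwise set $k = m - \ell$. We first turn $k$ points $a_1, \ldots, a_k \in S^\ell$ into orthonormal vectors $u_1, \ldots, u_k \in \RR^m$. Let $J_1: \RR^{\ell+1} \to \RR^m$ be the standard inclusion, and define $u_i = J_i a_i$ and, for $i < k$,
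$$ J_{i+1} z = J_i \left( z - \langle z, a_i \rangle a_i \right) + \langle z, a_i \rangle e_{\ell+i+1}. $$
By induction, $J_{i+1}$ is an isometry onto the orthogonal complement of $u_1, \ldots, u_i$ in $\RR^{\ell+i+1}$. Hence the $u_i$ are orthonormal. Moreover, $u_i$ is a continuous function of $a_1, \ldots, a_i$ which is odd in $a_i$.

Fix $q \geq 1$ and set $h = T/q$ and $N = qk$. Split $(a_1, \ldots, a_N) \in (S^\ell)^N$ into $q$ consecutive blocks of length $k$, and apply the above construction to each block. This yields $u_1, \ldots, u_N$. Let $\phi(a_1, \ldots, a_N)$ be the value of $F$ at the piecewise linear path whose increments over the $N$ equal subintervals of $[0,T]$ are $\sqrt{h} u_1, \ldots, \sqrt{h} u_N$. Apply Lemma \ref{lem_tree} to $\phi$ and follow a uniformly random branch of the tree. We get a random path $M^{(q)}$ for which $F(M^{(q)})$ is deterministic.

Conditionally on the first $j-1$ steps, the vector $u_j$ takes two opposite values with equal probability. Let $A^{(q)}$ be the piecewise linear matrix-valued path with increments $h \, u_j \otimes u_j$. Then both $M^{(q)}$ and $M^{(q)} \otimes M^{(q)} - A^{(q)}$ are martingales along the grid. The paths $A^{(q)}$ are $k$-Lipschitz, and the increment of $A^{(q)}$ over a block is $h$ times an orthogonal projection of rank $k$. By Burkholder's inequality, $\EE |M^{(q)}_s - M^{(q)}_{s'}|^4 \leq C_m |s - s'|^2$. Thus the pairs $(M^{(q)}, A^{(q)})$ are tight, and a subsequence converges in law to a pair $(M, A)$.

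The fourth moment bound gives uniform integrability. Hence $M$ and $M \otimes M - A$ are martingales in the filtration generated by $(M,A)$. For $s < s'$ we have $0 \leq A_{s'} - A_s \leq (s'-s) \Id$ and $\Tr (A_{s'} - A_s) = k(s'-s)$. So $M$ is $\ell$-deficient, with $Q_s = \Id - dA_s/ds$. Finally, $F(M)$ is a limit in law of constants.
\end{proof}

\section{The Langevin equation with missing noise}
\label{sec_langevin}

A log-concave probability measure $\mu$ on $\RR^n$ will be called {\it regular} if its density is $e^{-V}$, where $V$ is smooth and all of its derivatives of order at least two are bounded. Write $L = \Delta - \langle \nabla V, \nabla \rangle$ and $P_s = e^{sL}$. The solution of
\begin{equation}
X_s = X_0 - \int_0^s \nabla V(X_u) \, du + \sqrt{2} M_s \label{eq_langevin}
\end{equation}
is a continuous function of the point $X_0$ and of the path $M$. When $M$ is a Brownian motion, this is the Markov process with semigroup $P_s$ and invariant measure $\mu$. When $M$ is an $\ell$-deficient martingale and $X_0$ is measurable at time zero, we call $X$ a {\it deficient diffusion}, and we write $\Sigma_s = \supp X_s$. We measure the size of a non-empty closed set $A \subseteq \RR^n$ by
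$$ Z_\tau(A) = Z^\mu_\tau(A) = \int_{\RR^n} e^{-d(y,A)^2/(2\tau)} \, d\mu(y) \qquad \qquad (\tau > 0). $$
This quantity is non-decreasing in $\tau$ and in $A$.

\begin{lemma} \label{lem_monotone}
Let $\mu$ be regular and let $X$ be a deficient diffusion. Then for $s \geq 0$ and $h, \tau > 0$,
\begin{enumerate}
\item[(i)] $\displaystyle Z_\tau(\Sigma_{s+h}) \geq \left( \frac{\tau}{\tau + 2h} \right)^{\ell/2} Z_{\tau + 2h}(\Sigma_s)$,
\item[(ii)] $\displaystyle \mu \left( \Sigma_{s+h} + 2 \sqrt{\ell h} \, B^n \right) \geq \frac{1}{4} Z_h(\Sigma_s)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $x \in \Sigma_s$, $y \in \RR^n$ and $\eps > 0$, and set $A = \Sigma_{s+h}$. Condition on the event $|X_s - x| \leq \eps$, which has positive probability, and shift time by $s$. We obtain a deficient diffusion on $[0,h]$ with $|X_0 - x| \leq \eps$ and $X_h \in A$ almost surely.

Let us restore the missing noise. With $\tilde{W}$ an independent Brownian motion, the process $W = M + \int Q^{1/2} d\tilde{W}$ is a Brownian motion by L\'evy's theorem. Let $Y$ solve
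$$ dY_u = (v_u - \nabla V(Y_u)) \, du + \sqrt{2} \, dW_u $$
for an adapted drift $v$, and set $D = Y - X$. Since $V$ is convex and $\Tr Q \leq \ell$, It\^o's formula gives
\begin{equation}
d|D_u|^2 \leq \left( 2 \langle D_u, v_u \rangle + 2 \ell \right) du + d(\text{martingale}). \label{eq_coupling}
\end{equation}

For (i), take $Y_0 = y$ and $v_u = -2 D_u/\theta_u$, where $\theta_u = \tau + 2(h-u)$. By (\ref{eq_coupling}), the drift of $|D_u|^2/(2\theta_u)$ is at most $\ell/\theta_u - |v_u|^2/4$. Therefore
\begin{equation}
\EE \left[ \frac{|D_h|^2}{2\tau} + \frac14 \int_0^h |v_u|^2 du \right] \leq \frac{(|x-y| + \eps)^2}{2(\tau + 2h)} + \frac{\ell}{2} \log \frac{\tau + 2h}{\tau}. \label{eq_cost}
\end{equation}
We combine this with the easy half of the Bou\'e-Dupuis formula \cite{BD},
\begin{equation}
-\log P_h (e^{-g})(y) \leq \EE \left[ g(Y_h) + \frac14 \int_0^h |v_u|^2 du \right]. \label{eq_BD}
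\end{equation}
To verify (\ref{eq_BD}) for a smooth $g$ which is bounded along with its derivatives, set $\psi_u = -\log P_{h-u} e^{-g}$. The drift of $\psi_u(Y_u)$ equals $|\nabla \psi_u|^2 + \langle v_u, \nabla \psi_u \rangle \geq -|v_u|^2/4$. By approximation, (\ref{eq_BD}) holds for $g = d(\cdot, A)^2/(2\tau)$, and for this function $g(Y_h) \leq |D_h|^2/(2\tau)$. Letting $\eps \to 0$ in (\ref{eq_cost}), we get
$$ P_h(e^{-g})(y) \geq \left( \frac{\tau}{\tau + 2h} \right)^{\ell/2} e^{-|x-y|^2/(2(\tau + 2h))}. $$
Now take the supremum over $x \in \Sigma_s$ and integrate with respect to $d\mu(y)$.

For (ii), take $Y_0 = X_0$ and $v = 0$, and let $g$ be the indicator function of $A + 2\sqrt{\ell h} B^n$. By (\ref{eq_coupling}) we have $\EE |D_h|^2 \leq 2 \ell h$, so $\EE P_h g(X_0) \geq 1/2$ by Markov's inequality. Wang's Harnack inequality \cite{Wang} states that for convex $V$ and bounded $g \geq 0$,
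$$ (P_h g(z))^2 \leq P_h(g^2)(y) \cdot e^{|z-y|^2/(2h)} \qquad \qquad (y, z \in \RR^n). $$
Letting $\eps \to 0$ we find that $P_h g(y) \geq e^{-|x-y|^2/(2h)}/4$, and we conclude as before.
\end{proof}

Lemma \ref{lem_monotone} transfers a lower bound at one scale to all smaller scales. The following definition describes what is needed at that one scale.

\begin{definition}[``sampler'']
An $(\ell, \tau, a)$-sampler for a probability measure $\mu$ on $\RR^n$ is a continuous map $\Psi: \cC_T^m \to \RR^n$, for some $T > 0$ and $m \geq n$, such that
$$ Z_\tau^\mu(\supp \Psi(M)) \geq a \qquad \text{for every $\ell$-deficient martingale} \ M. $$
\end{definition}

Write $\mu_\eps$ for the convolution of $\mu$ with the centered Gaussian of covariance $\eps \Id$. If $\mu$ is log-concave then $\mu_\eps$ is regular. Indeed, the higher derivatives of its potential are expressed through cumulants of $(1/\eps)$-uniformly log-concave measures. Since $d(y+z, A)^2 \leq 2 d(y,A)^2 + 2|z|^2$, an $(\ell, \tau, a)$-sampler for $\mu$ is an $(\ell, 2\tau, a/2)$-sampler for $\mu_\eps$ when $\eps$ is small.

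\begin{proposition} \label{prop_sampler}
Let $\mu$ be a log-concave probability measure on $\RR^n$. Assume that $\mu_\eps$ has an $(\ell, \tau, a)$-sampler for all sufficiently small $\eps > 0$. Then for any continuous $f: \RR^n \to \RR^\ell$ there exists $t \in \RR^\ell$ with
\begin{equation}
\mu(f^{-1}(t) + r B^n) \geq \frac{a}{4} \left( \frac{r}{\sqrt{8 \ell \tau}} \right)^\ell \qquad \text{for all} \ 0 < r \leq 2 \sqrt{\ell \tau}. \label{eq_allscales}
\end{equation}
\end{proposition}

\begin{proof}
Composing $f$ with a homeomorphism of $\RR^\ell$ onto an open cube, we may assume that $f$ is bounded. Fix $\eps$, and let $\Psi: \cC^m_T \to \RR^n$ be a sampler for $\mu_\eps$. Given $w \in \cC^m_{T + \tau}$, solve the equation (\ref{eq_langevin}) of $\mu_\eps$ on $[0, \tau]$, starting from $X_0 = \Psi(w|_{[0,T]})$ and driven by the first $n$ coordinates of $w_{T+s} - w_T$. The functional $F(w) = f(X_\tau)$ is continuous. Theorem \ref{thm_BU} thus provides a deficient diffusion and a point $t_\eps$ such that $Z_\tau(\Sigma_0) \geq a$ and $\Sigma_\tau \subseteq f^{-1}(t_\eps)$. Write $r = 2\sqrt{\ell h}$ with $0 < h \leq \tau$. By the two parts of Lemma \ref{lem_monotone},
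$$ \mu_\eps(f^{-1}(t_\eps) + r B^n) \geq \frac{Z_h(\Sigma_{\tau - h})}{4} \geq \frac14 \left( \frac{h}{2\tau - h} \right)^{\ell/2} Z_{2\tau - h}(\Sigma_0) \geq \frac{a}{4} \left( \frac{h}{2\tau} \right)^{\ell/2}. $$
This is (\ref{eq_allscales}) for $\mu_\eps$.

We pass to the limit as in \cite{K}. Along a sequence $\eps \to 0$ we have $t_\eps \to t$. By compactness, for any $R, \delta > 0$ we eventually have $f^{-1}(t_\eps) \cap R B^n \subseteq f^{-1}(t) + \delta B^n$. Consequently
$$ \left( f^{-1}(t_\eps) + r B^n \right) \cap (R - r) B^n \subseteq f^{-1}(t) + (r + \delta) B^n. $$
The set on the right is closed, and $\mu_\eps \to \mu$ weakly. We obtain (\ref{eq_allscales}) by letting $\eps \to 0$, then $R \to \infty$ and $\delta \to 0$.
\end{proof}

\section{The Poincar\'e and log-Sobolev inequalities}
\label{sec_poincare}

In this section we prove Theorem \ref{thm_measure}. The samplers are obtained by running (\ref{eq_langevin}) from a fixed point. In the next three lemmas $\mu$ is regular, and we abbreviate $C_P = C_P(\mu)$ and $C_{LS} = C_{LS}(\mu)$.

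\begin{lemma} \label{lem_static}
Let $\tau = \min \{ 2 \ell C_P, C_{LS} \}$. Then for any non-empty closed set $A \subseteq \RR^n$,
$$ Z_{4\tau}(A) \geq \min \left\{ 4^\ell Z_\tau(A), \ \sqrt{Z_\tau(A)/2} \right\}. $$
\end{lemma}

\begin{proof}
Write $z(u) = Z_u(A)$ and $g = \exp(-d(\cdot, A)^2/(4u))$. Then
$$ \int g^2 d\mu = z(u), \qquad \int g \, d\mu = z(2u), \qquad \int |\nabla g|^2 d\mu \leq \frac{z'(u)}{2}. $$
Suppose that $\tau = 2 \ell C_P$. The Poincar\'e inequality gives $z(u) - z(2u)^2 \leq C_P z'(u)/2$. If $z(2u)^2 \geq z(u)/2$ for some $u \in [\tau, 2\tau]$, then $z(4\tau) \geq \sqrt{z(\tau)/2}$ by monotonicity. Otherwise $z' \geq z/C_P$ throughout $[\tau, 2\tau]$, and $z(2\tau) \geq e^{2\ell} z(\tau)$.

Suppose that $\tau = C_{LS}$. We argue as in \cite{BGL}. The log-Sobolev inequality for $g$ gives $-u z' - z \log z \leq \tau z'$, which means that $(\tau + u) \log z(u)$ is non-decreasing. Hence $z(4\tau) \geq z(\tau)^{2/5} \geq \sqrt{z(\tau)}$.
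\end{proof}

\begin{lemma} \label{lem_sampler1}
The measure $\mu$ has an $(\ell, \tau, 4^{-\ell}/8)$-sampler with $\tau = \min \{ 2 \ell C_P, C_{LS} \}$.
\end{lemma}

\begin{proof}
Let $X$ be a deficient diffusion with $X_0 = 0$. Set $z_k = Z_\tau(\Sigma_{3k\tau/2})$ and $a = 4^{-\ell}/8$. By Lemma \ref{lem_monotone}(i) and Lemma \ref{lem_static},
$$ z_{k+1} \geq 2^{-\ell} \min \left\{ 4^\ell z_k, \sqrt{z_k/2} \right\} \geq 2 \min \{ z_k, a \}. $$
The number $z_0 = Z_\tau(\{0\})$ is positive and does not depend on the martingale. Thus $z_k \geq a$ for some $k$ that depends only on $\mu$ and $\ell$. We take $\Psi(M) = X_{3k\tau/2}$.
\end{proof}

\begin{lemma} \label{lem_sampler2}
The measure $\mu$ has an $(\ell, T, e^{-3\ell})$-sampler with $T = 2 C_P \log (en/\ell)$.
\end{lemma}

\begin{proof}
Let $U$ be a smooth vector field, bounded along with its derivatives, and let $\delta U = \langle U, \nabla V \rangle - \mathrm{div} \, U$. Integration by parts gives
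$$ \int (\delta U)^2 d\mu = \int \left[ \Tr \big( (\nabla U)^2 \big) + \langle \nabla^2 V \, U, U \rangle \right] d\mu, \qquad \int \langle U, \theta \rangle d\mu = \int \delta U \cdot \langle x, \theta \rangle d\mu. $$
Since $\int \delta U d\mu = 0$ and $Var_\mu \langle x, \theta \rangle \leq C_P |\theta|^2$, we have $|\int U d\mu|^2 \leq C_P \int (\delta U)^2 d\mu$. Adding the Poincar\'e inequality for the components of $U$, we get
\begin{equation}
\int |U|^2 d\mu \leq C_P \int \left[ 2 \| \nabla U \|^2 + \langle \nabla^2 V \, U, U \rangle \right] d\mu. \label{eq_vector}
\end{equation}

Let $Y_s^x$ solve (\ref{eq_langevin}) with initial point $x$, where one Brownian motion is used for all $x$. Let $J_s(x)$ be the Jacobian matrix of $x \mapsto Y_s^x$, so that $\partial_s J_s = -\nabla^2 V(Y_s^x) J_s$. The matrix field $G_s = \EE J_s^* J_s$ is smooth, with bounded derivatives on bounded time intervals. By the Markov property,
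$$ \partial_s G_s = L G_s - \nabla^2 V \, G_s - G_s \nabla^2 V, \qquad G_0 = \Id. $$
Applying (\ref{eq_vector}) to the columns of $G_s$,
$$ \frac{d}{ds} \int \| G_s \|^2 d\mu = - \int \left[ 2 \| \nabla G_s \|^2 + 4 \Tr (G_s \nabla^2 V G_s) \right] d\mu \leq -\frac{1}{C_P} \int \| G_s \|^2 d\mu. $$
By the Cauchy-Schwarz inequality, $\int \EE \| J_T \|^2 d\mu = \int \Tr G_T \, d\mu \leq n e^{-T/(2C_P)} = \ell/e$. The Poincar\'e inequality for the map $x \mapsto Y_T^x$ now shows that $\iint \EE |Y_T^x - Y_T^y|^2 d\mu \, d\mu \leq 2 C_P \ell/e$. Hence there is a point $x_0$ with
$$ \int \EE |Y_T^{x_0} - Y_T^y|^2 d\mu(y) \leq \ell T/e. $$
Let $X$ be any deficient diffusion with $X_0 = x_0$, and drive the processes $Y^x$ by the Brownian motion $W$ from the proof of Lemma \ref{lem_monotone}. By (\ref{eq_coupling}) we have $\EE |X_T - Y_T^{x_0}|^2 \leq 2 \ell T$. Since $\mu$ is invariant, $\int d(y, \Sigma_T)^2 d\mu(y) \leq 2(2 \ell T + \ell T/e) \leq 5 \ell T$. Jensen's inequality gives $Z_T(\Sigma_T) \geq e^{-3\ell}$.
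\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_measure}]
By tensorization, $C_P(\mu_\eps) \leq C_P(\mu) + \eps$ and $C_{LS}(\mu_\eps) \leq C_{LS}(\mu) + \eps$. By Lemmas \ref{lem_sampler1} and \ref{lem_sampler2}, the measure $\mu_\eps$ has an $(\ell, 3\sigma^2, e^{-4\ell})$-sampler for all small $\eps$. Proposition \ref{prop_sampler} completes the proof.
\end{proof}

\section{Product measures and random clocks}
\label{sec_product}

Let $\lambda$ be the logistic measure on the line. Its distribution function is $\Phi(x) = 1/(1 + e^{-x})$ and its density is $p = \Phi (1 - \Phi)$. Thus $e^{-|x|}/4 \leq p(x) \leq e^{-|x|}$, and the generator is $Lw = w'' - b w'$ with $b(x) = \tanh(x/2)$. The measure $\lambda^{\otimes n}$ is regular. Theorem \ref{thm_product} will follow from the next proposition.

\begin{proposition} \label{prop_logistic}
For $1 \leq \ell \leq n$, the measure $\lambda^{\otimes n}$ has an $(\ell, 1, e^{-C\ell})$-sampler.
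\end{proposition}

The idea is the following. Far from the origin, each coordinate drifts inwards at unit speed. Running it for a fixed time $\eta$ blurs its position by $\sqrt{\eta}$, while running it for a {\it random} time of order $\eta$ blurs its position by $\eta$. We give each coordinate its own independent clock. The gain makes the losses from the various scales summable.

\medskip We begin in one dimension. For $\eta > 0$ let $R_\eta = (1 - \eta L)^{-1}$ and
$$ U_\eta = R_\eta^3 = \int_0^\infty \pi(u) P_u \, du, \qquad \text{where} \quad \pi(u) = \frac{u^2 e^{-u/\eta}}{2 \eta^3}. $$
Write $k_j(x,y)$ for the kernel of $R_\eta^j$ with respect to $\lambda$, and $k = k_3$. The Green's function $k_1$ is positive, continuous and symmetric. For $j = 2,3$ the kernel $k_j$ is positive, symmetric and $C^2$ in each variable, with $\eta L_x k_j = k_j - k_{j-1} = \eta L_y k_j$.

\begin{lemma} \label{lem_1d}
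Set $\kappa = 1 + \min \{ \eta^{-1}, \eta^{-1/2} \}$. Then:
\begin{enumerate}
\item[(i)] $|\partial_x k| \leq \kappa k$ and $|\partial_x^2 k| \leq C_\eta k$, where $C_\eta$ depends only on $\eta$.
\item[(ii)] For every $x$, we have $\int (\partial_x \log k(x,y))^2 k(x,y) \, d\lambda(y) \leq C/(\eta + \eta^2)$.
\item[(iii)] If $g$ is a Lipschitz $C^1$ function, then $|(U_\eta g)'| \leq U_\eta |g'|$ and
$$ |(U_\eta g)''|^2 \leq \frac{C}{\eta + \eta^2} \, U_\eta(g'^2). $$
\end{enumerate}
\end{lemma}

\begin{proof}
Abbreviate $U = U_\eta$. For $j = 2,3$ the function $w = k_j(\cdot, y)$ satisfies $\eta Lw \leq w$. Hence $v = w'/w$ satisfies $v' \leq 1/\eta + |v| - v^2$, and the right-hand side is negative when $|v| > \kappa$. If $v < -\kappa$ at some point, then $v$ blows up at a finite point to the right of it. If $v > \kappa$ at some point, then $v$ blows up to the left of it. Thus $|\partial_x \log k_j| \leq \kappa$. Since $|b| \leq 1$, it follows that $k_3 = R_\eta k_2 \geq c_\eta k_2$. Therefore $|L_x k| \leq C_\eta k$, and (i) is proven. In particular, for $g \geq 0$,
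\begin{equation}
Ug(y) \leq e^{\kappa |x-y|} Ug(x). \label{eq_harnack}
\end{equation}

Now let $g$ be either bounded and continuous, or Lipschitz and $C^1$. Set $w = Ug$ and $q = Lw = -\int_0^\infty \pi'(u) P_u g \, du$. In both cases $w'$ is bounded. We have $\int \pi'^2/\pi = \eta^{-2}$, and $|(P_u g)'| \leq P_u |g'|$ by log-concavity. This proves the first part of (iii). By the Cauchy-Schwarz inequality it also gives, in the two respective cases,
\begin{equation}
|q| \leq \eta^{-1} \sqrt{U(g^2)}, \qquad \qquad |q'| \leq \eta^{-1} \sqrt{U(g'^2)}. \label{eq_q}
\end{equation}

Assume that $\eta \geq 2$, so that $\kappa \leq 3/2$. Since $(pw')' = pq$,
\begin{equation}
p(x) w'(x) = \int_{-\infty}^x pq = - \int_x^\infty pq. \label{eq_stein}
\end{equation}
We use the first expression for $x \leq 0$ and the second for $x \geq 0$. By (\ref{eq_harnack}) and (\ref{eq_q}),
$$ |w'(x)| \leq 4 \int e^{-|x-y|} |q(y)| \, dy \leq \frac{4}{\eta} \sqrt{U(g^2)(x)} \int e^{-|z|/4} dz. $$
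This proves (ii) by duality. Next, average the two expressions in (\ref{eq_stein}) with the weights $1 - \Phi(x)$ and $\Phi(x)$, and integrate by parts. We find
$$ w'(x) = -(1 + e^{-x}) \int_{-\infty}^x \Phi q' \, - \, (1 + e^x) \int_x^\infty (1 - \Phi) q', $$
and hence
$$ w''(x) = e^{-x} \int_{-\infty}^x \Phi q' \, - \, e^x \int_x^\infty (1 - \Phi) q'. $$
Thus $|w''(x)| \leq \int e^{-|x-y|} |q'(y)| dy$, and (iii) follows from (\ref{eq_harnack}) and (\ref{eq_q}) in the same way.

Assume that $\eta \leq 2$. Then (ii) follows from (i). For (iii), fix $x$ and set $m^2 = U(g'^2)(x)$. On the interval $[x, x + \sqrt{\eta}]$ we have $|w'| \leq Cm$ and $|q'| \leq Cm/\eta$, by (\ref{eq_harnack}) and (\ref{eq_q}). By the mean value theorem, $|w''| \leq Cm/\sqrt{\eta}$ at some point of this interval. Moreover, $|(pw'')'|/p = |q' + b' w'| \leq Cm/\eta$ on the interval, and $p$ varies there by a bounded factor. Hence $|w''(x)| \leq Cm/\sqrt{\eta}$.
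\end{proof}

From now on $\mu = \lambda^{\otimes n}$, and $U_\eta$ denotes the tensor product of $n$ copies of the one-dimensional operator.

\begin{lemma} \label{lem_hessian}
For any Lipschitz $C^1$ function $g: \RR^n \to \RR$, pointwise in $\RR^n$,
$$ \| \nabla^2 U_\eta g \|^2 \leq \frac{C}{\eta + \eta^2} \, U_\eta(|\nabla g|^2). $$
\end{lemma}

\begin{proof}
Fix $x$ and $j$. Factor $U_\eta = U' U^{(j)}$, where $U^{(j)}$ acts on the $j^{th}$ coordinate and $U'$ acts on the others. With $x_j$ frozen, let $\tilde{g} = \partial_j U^{(j)} g$. Then $\tilde{g}^2 \leq U^{(j)} ((\partial_j g)^2)$. For $i \neq j$, the derivative $\partial_i \partial_j U_\eta g(x)$ is the integral of $\tilde{g}$ against the function $y \mapsto \partial_{x_i} \log k(x_i, y_i)$, with respect to the product measure $U'(x, dy)$. These functions have mean zero and depend on distinct coordinates, so they are orthogonal. Bessel's inequality and Lemma \ref{lem_1d}(ii) give
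$$ \sum_{i \neq j} (\partial_i \partial_j U_\eta g)^2 \leq \frac{C}{\eta + \eta^2} \, U_\eta ((\partial_j g)^2). $$
The same bound holds for $(\partial_j^2 U_\eta g)^2$, by Lemma \ref{lem_1d}(iii) and Jensen's inequality. Now sum over $j$.
\end{proof}

Let $X$ be a deficient diffusion for $\mu$ with $X_0 = 0$, and let $\rho_s$ be the law of $X_s$. The measure $\rho_s U_\eta$ has the density $h(y) = \EE \prod_i k(X_s^i, y_i)$ with respect to $\mu$. Its entropy and Fisher information are
$$ H_\eta(s) = \int h \log h \, d\mu, \qquad \qquad I_\eta(s) = \int \frac{|\nabla h|^2}{h} \, d\mu. $$
The random variable $\sup_{s \leq T} |X_s|$ has all exponential moments. Thus Lemma \ref{lem_1d}(i) shows that $|\partial_i h| \leq \kappa h$ and $|\partial_i^2 h| \leq C_\eta h$. By dominated convergence, it also shows that $H_\eta$ and $I_\eta$ are finite and continuous in $s$. We write $W_2$ for the quadratic Wasserstein distance, and $D^-$ for the upper left Dini derivative. Part (i) of the next lemma is in the spirit of the work of Ledoux, Nourdin and Peccati \cite{LNP}, with $Q$ playing the role of a Stein discrepancy.

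\begin{lemma} \label{lem_entropy}
For all $s, \eta > 0$:
\begin{enumerate}
\item[(i)] $D^- H_\eta(s) \leq -I_\eta(s)/2 + C \ell/(\eta + \eta^2)$.
\item[(ii)] $W_2(\rho_s U_\eta, \rho_s U_{2\eta}) \leq 7 \eta \sqrt{I_\eta(s)}$ and $H_\eta(s) - H_{2\eta}(s) \leq 7 \eta I_\eta(s)$.
\item[(iii)] $H_\eta(s) \leq Cn/\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $h$ be the density at time $s$, and let $G = U_\eta \log h$. The function $G$ is $C^2$, with bounded gradient and Hessian. By Gibbs' inequality, $H_\eta(s') \geq \EE G(X_{s'})$ for all $s'$, with equality at $s' = s$. The drift of $G(X_s)$ is $LG - \Tr (Q_s \nabla^2 G)$, and $\| Q_s \|^2 \leq \ell$. Hence
$$ D^- H_\eta(s) \leq \EE \, LG(X_s) + \sqrt{\ell} \cdot \EE \| \nabla^2 G(X_s) \|. $$
Since $L_x k = L_y k$, the first term equals $\int (Lh) \log h \, d\mu = -I_\eta(s)$. By Lemma \ref{lem_hessian}, the second term is at most $C \sqrt{\ell I_\eta(s)/(\eta + \eta^2)}$. This implies (i).

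(ii) In one dimension, $R_{2\eta} = R_\eta (1 + R_{2\eta})/2$. Consequently $\rho_s U_{2\eta}$ is the average of the measures $(\rho_s U_\eta) P_u$, where $P_u = P_{u_1} \otimes \cdots \otimes P_{u_n}$. Here the $u_i \geq 0$ are independent, and each is stochastically dominated by a sum of three independent exponential variables of mean $2\eta$. Thus $\EE u_i^2 \leq 48 \eta^2$. For fixed $u$ and $0 \leq \theta \leq 1$, the densities $h_\theta = P_{\theta u} h$ solve the continuity equation with the bounded velocity field $(-u_i \partial_i \log h_\theta)_{i \leq n}$. Since $|\partial_i h_\theta| \leq P_{\theta u} |\partial_i h|$, the Cauchy-Schwarz inequality gives $\int (\partial_i h_\theta)^2/h_\theta \, d\mu \leq \int (\partial_i h)^2/h \, d\mu$. By the Benamou-Brenier inequality \cite[Theorem 8.3.1]{AGS},
$$ W_2^2(\rho_s U_\eta, \rho_s U_\eta P_u) \leq \sum_{i=1}^n u_i^2 \int \frac{(\partial_i h)^2}{h} \, d\mu. $$
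The first claim follows by averaging over $u$, as $W_2^2$ is convex. The second claim then follows from the HWI inequality \cite[Corollary 20.13]{Vil}. It states that entropy and Fisher information relative to a log-concave measure satisfy $H(\nu) - H(\nu') \leq W_2(\nu, \nu') \sqrt{I(\nu)}$.

(iii) The drift of $\cosh(X_s^i/2)$ is at most $1/2 - \cosh(X_s^i/2)/4$. Hence $\EE \cosh(X_s^i/2) \leq 2$ and $\EE (X_s^i)^2 \leq 8$ for all $s$. By \cite[Lemma 4.2]{BGL}, the entropy of $\delta_x P_u$ relative to $\lambda$ is at most $W_2^2(\delta_x, \lambda)/(4u)$. Entropy is convex and is additive for products, while $\int \pi(u) du/u = 1/(2\eta)$. This yields (iii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_logistic}]
By parts (i) and (ii) of Lemma \ref{lem_entropy},
$$ D^- H_\eta \leq -\frac{H_\eta - H_{2\eta}}{14 \eta} + \frac{C \ell}{\eta + \eta^2}. $$
Gronwall's lemma gives
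$$ H_\eta(s) \leq e^{-s/(28\eta)} H_\eta(s/2) + \max_{[s/2, s]} H_{2\eta} + \frac{C \ell}{1 + \eta}. $$
Let $\overline{H}_\eta = \limsup_{s \to \infty} \sup_X H_\eta(s)$, where the supremum runs over all deficient diffusions starting at the origin. By Lemma \ref{lem_entropy}(iii), this number is finite and tends to zero as $\eta \to \infty$. We have just shown that $\overline{H}_\eta \leq \overline{H}_{2\eta} + C\ell/(1 + \eta)$. Summing over dyadic values of $\eta$,
$$ \overline{H}_{2^{-j}} \leq C \ell (1 + j) \qquad \qquad (j = 0, 1, 2, \ldots). $$

Fix $J \geq 1$ with $2^J \geq n$. There exists $T > 1$, independent of $X$, such that $H_{2^{-j}}(s) \leq C \ell (1 + j)$ for all $0 \leq j \leq J$ and $s \in [T-1, T]$. Integrating Lemma \ref{lem_entropy}(i), we get $\int_{T-1}^T I_{2^{-j}}(s) ds \leq C \ell \, 2^j$ for these $j$. Since $|b| \leq 1$, we also have $W_2^2(\rho_s, \rho_s U_\eta) \leq C n \eta$ for $\eta \leq 1$. By Lemma \ref{lem_entropy}(ii) and the triangle inequality,
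$$ \int_{T-1}^T W_2(\rho_s, \rho_s U_1) \, ds \leq C \sqrt{n 2^{-J}} + C \sum_{j=1}^J 2^{-j} \sqrt{\ell \, 2^j} \leq C_1 \sqrt{\ell}. $$
Choose $s \in [T-1, T]$ with $W_2(\rho_s, \rho_s U_1) \leq C_1 \sqrt{\ell}$. By Jensen's inequality,
$$ \log Z_1(\Sigma_s) \geq -H_1(s) - \frac12 \int d(y, \Sigma_s)^2 \, d(\rho_s U_1)(y) \geq -C\ell. $$
Lemma \ref{lem_monotone}(i) now gives $Z_1(\Sigma_T) \geq 3^{-\ell/2} Z_1(\Sigma_s) \geq e^{-C\ell}$. Thus $\Psi(M) = X_T$ is the desired sampler.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_product}]
A log-concave density $\vphi$ on the line, with variance at most one and distribution function $F$, satisfies $\vphi \geq \min \{ F, 1-F \}/\sqrt{3}$ (Bobkov \cite{Bob}). Hence the map $F^{-1} \circ \Phi$, which pushes $\lambda$ forward to $\vphi$, is $\sqrt{3}$-Lipschitz. Composing the sampler of Proposition \ref{prop_logistic} with the product of these maps, we conclude that
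\begin{equation}
\text{the given product measure has an $(\ell, 3, e^{-C\ell})$-sampler.} \label{eq_prodsampler}
\end{equation}
The theorem follows from Proposition \ref{prop_sampler} and the remark preceding it.
\end{proof}

\section{From measures to convex bodies}
\label{sec_bodies}

Let $K \subseteq \RR^n$ be a convex body of volume one, let $\mu_K$ be the uniform measure on $K$, and let $f: K \to \RR^\ell$ be continuous. The nearest-point map $\pi_K: \RR^n \to K$ is $1$-Lipschitz and fixes $K$. Hence
$$ K \cap \left( (f \circ \pi_K)^{-1}(t) + r B^n \right) \subseteq f^{-1}(t) + r B^n. $$
Recall that $\beta_\ell \leq (2\pi e/\ell)^{\ell/2}$. We see that if $\mu_K$ satisfies the conclusion (\ref{eq_waist}) with a parameter $\sigma$, then for some $t$,
\begin{equation}
Vol^*_{n-\ell}(f^{-1}(t)) \geq (c/\sigma)^\ell. \label{eq_content}
\end{equation}

For a probability measure $\nu$ on $\RR^k$ with a log-concave density $\vphi$, the isotropic constant is $L_\nu = (\sup \vphi)^{1/k} (\det Cov(\nu))^{1/(2k)}$. We use three known results.
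\begin{itemize}
\item The slicing theorem \cite{KL} states that $L_\nu \leq C$. The reverse bound $L_\nu \geq c$ is classical.
\item The KLS theorem \cite{BKL, BK} states that $C_P(\nu) \leq C \| Cov(\nu) \|_{op}$.
\item By \cite{OAI}, if $\nu$ is centered and all linear functionals $\langle \cdot, \theta \rangle$ with $|\theta| = 1$ are subgaussian with parameter $a$, then $C_{LS}(\nu) \leq C a^2$. This is needed only for Corollary \ref{cor_bodies}(i), and for the case $p > 2$ of Corollary \ref{cor_bodies}(ii).
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm_main}]
We have $Cov(\mu_K) = L_{\mu_K}^2 \Id$, and so $C_P(\mu_K) \leq C$. The first of the two bounds follows from Theorem \ref{thm_measure} and (\ref{eq_content}).

The second bound is trivial for $\ell = n$. For $\ell < n$ we follow Klartag's argument. By \cite[Theorem 1.2]{K},
$$ \sup_t Vol^*_{n-\ell}(f^{-1}(t)) \cdot \sup_E Vol_\ell(K \cap E) \geq 1, $$
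where $E$ runs over the affine $\ell$-dimensional subspaces. If $\nu$ is the marginal of $\mu_K$ on $E^\perp$, then $Vol_\ell(K \cap E) \leq (L_\nu/L_{\mu_K})^{n-\ell} \leq C^{n-\ell}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_bodies}]
In (i), the linear functionals of norm one are subgaussian with parameter $C A L_{\mu_K} \leq C_1 A$. Hence $C_{LS}(\mu_K) \leq C A^2$, and Theorem \ref{thm_measure} applies. The $\ell_p^n$-balls with $p \geq 2$ have bounded $\psi_2$-constants \cite{BGMN}.

It remains to treat $1 \leq p \leq 2$ and the simplex, for which we set $p = 1$. Let $N = n+1$. There is a product measure $\nu$ on $\RR^N$, and an orthogonal projection $\Pi$ onto an $n$-dimensional subspace, such that
$$ \Theta(x) = N^{1/p} \, \Pi (x/\| x \|_p) $$
pushes $\nu$ forward to the uniform probability measure $\mu$ on a dilate of $K$. For the simplex, the factors of $\nu$ are standard exponential. For the ball, $n$ factors have density proportional to $e^{-|u|^p}$, and the last is the law of the $p^{th}$ root of a standard exponential variable \cite[Theorem 1]{BGMN}. The dilation factor lies between two universal constants. All factors of $\nu$ are log-concave, with densities bounded by $C$ and with $\EE e^{|x_i|/2} \leq C$.

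Let $\nu'$ be the conditioning of $\nu$ to the cube $[-b,b]^N$, where $b = C_0 \log (eN/\ell)$. For a suitable $C_0$, each coordinate leaves $[-b,b]$ with probability at most $\ell/(2N)$, and so $\nu' \leq e^\ell \nu$. By (\ref{eq_prodsampler}) and scaling, $\nu'$ has an $(\ell, \tau, e^{-C_1 \ell})$-sampler $\Psi$, with a universal constant $\tau$. Consider the set
$$ G = \left\{ x \in \RR^N \, ; \, |x| \leq A \sqrt{N}, \ \| x \|_p \geq \delta N^{1/p} \right\}. $$
Under $\nu'$ we have $\EE e^{x_i^2/(4b)} \leq 1 + \EE (x_i^2 e^{|x_i|/4})/(4b) \leq 1 + C/b$. Thus the first condition in the definition of $G$ fails with $\nu'$-probability at most $\exp((C - A^2/4) N/b)$, while $N/b \geq \ell/C_0$. The second condition fails with probability at most $(C\delta)^N$, by a volume estimate. We may therefore fix universal constants $A$ and $\delta$ so that $\nu'(G) \geq 1 - e^{-C_1 \ell}/2$.

Since $\| x - y \|_p \leq N^{1/p - 1/2} |x-y|$, the map $\Theta$ is Lipschitz on $G$ with the constant $C_2 = 1/\delta + A/\delta^2$. By Kirszbraun's theorem, $\Theta|_G$ has a $C_2$-Lipschitz extension $\tilde{\Theta}$ to $\RR^N$. If $\Sigma = \supp \Psi(M)$, then
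$$ Z^\mu_{C_2^2 \tau} \left( \supp \tilde{\Theta}(\Psi(M)) \right) \geq \int_G e^{-d(y, \Sigma)^2/(2\tau)} d\nu(y) \geq e^{-\ell} \left( e^{-C_1 \ell} - \frac{e^{-C_1 \ell}}{2} \right). $$
So $\tilde{\Theta} \circ \Psi$ is an $(\ell, C, e^{-C\ell})$-sampler for $\mu$. We conclude by Proposition \ref{prop_sampler} and (\ref{eq_content}).
\end{proof}

\section{Heavily covered points}
\label{sec_selection}

In this section we deduce Theorem \ref{thm_selection} from Theorem \ref{thm_product}. The link is that $d+1$ independent exponential variables out of many are tied for the maximum on a set of codimension $d$ whose weighted volume is at most one. We identify a face of a simplex with its set of vertices. For a continuous map $F$ from a simplex to $\RR^d$, let $\alpha(F)$ be the largest proportion of $d$-dimensional faces whose images have a common point. We begin with a general position argument.

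\begin{lemma} \label{lem_generic}
Let $N \geq d+1$, let $F: \Delta^{N-1} \to \RR^d$ be continuous and let $n$ be a multiple of $N$. Then there is a continuous map $G: \Delta^{n-1} \to \RR^d$ with $\alpha(G) \leq \alpha(F)$ and the following property. For any $t \in \RR^d$ there is a set of at most $d^2$ vertices that meets every face of dimension less than $d$ whose image under $G$ contains $t$.
\end{lemma}

\begin{proof}
By compactness there exists $\eps > 0$ such that whenever the images under $F$ of some faces all lie within distance $\eps$ of one point, these images have a common point. Let $\pi: \Delta^{n-1} \to \Delta^{N-1}$ be a simplicial map that sends $n/N$ vertices to each vertex. Let $G$ be a uniform $\eps$-approximation of $F \circ \pi$ which is affine on the simplices of a fine subdivision, and which maps the vertices of the subdivision to generic points.

Generically, $d+1$ affine subspaces of dimension less than $d$ in $\RR^d$, spanned by disjoint sets of points, have no common point. Hence at most $d$ pairwise disjoint faces of dimension less than $d$ contain $t$ in their images. The union of a maximal such family is the required set of vertices.

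Given $t$, there is a point $t'$ such that $t' \in F(\pi(S))$ whenever $t \in G(S)$. If $S$ is a uniformly random $d$-dimensional face of $\Delta^{n-1}$, then by symmetry, adding random vertices to $\pi(S)$ produces a uniformly random $d$-dimensional face of $\Delta^{N-1}$. Therefore $\alpha(G) \leq \alpha(F)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_selection}]
Let $n \geq d+2$ be a multiple of $N$, and let $G$ be as in Lemma \ref{lem_generic}. Fix $0 < r < 1$ and set $\delta = r/\sqrt{d+1}$. For $x \in \RR^n$, let $w(x) \in \Delta^{n-1}$ be the point whose barycentric coordinates are proportional to
$$ \Big( x_i - \max_j x_j + \delta \Big)_+ \qquad \qquad (i = 1, \ldots, n). $$
The map $f = G \circ w: \RR^n \to \RR^d$ is continuous. Let $Y_1, \ldots, Y_n$ be independent standard exponential variables. By Theorem \ref{thm_product} there exists $t \in \RR^d$ such that the event $Y \in f^{-1}(t) + r B^n$ has probability at least $(cr/\sqrt{d})^d$. We proceed to bound this probability from above.

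Let $Y_{(1)} > Y_{(2)} > \ldots$ be the order statistics, and let $S$ be the set of indices of the $d+1$ largest coordinates. The face $S$ is uniformly distributed and is independent of the order statistics. The differences $Y_{(i)} - Y_{(d+2)}$, for $i \leq d+1$, are distributed as the order statistics of $d+1$ independent standard exponential variables.

Suppose that $|Y - x| \leq r$ and $f(x) = t$, and let $S'$ be the support of $w(x)$. Then $t \in G(S')$, and $Y_i \geq Y_{(1)} - 3r$ for all $i \in S'$. One of the following must occur.
\begin{enumerate}
\item[(a)] $S' \not\subseteq S$. Then $Y_{(1)} - Y_{(d+2)} \leq 3r$, an event of probability at most $(3r)^{d+1}$.
\item[(b)] $S' \subsetneq S$. Then $S$ meets the set of at most $d^2$ vertices from Lemma \ref{lem_generic}, an event of probability at most $d^2(d+1)/n$.
\item[(c)] $S' = S$. Then $t \in G(S)$, and the vector $(Y_{(1)}, \ldots, Y_{(d+1)})$ lies within distance $r + \delta \sqrt{d+1} = 2r$ of the diagonal line in $\RR^{d+1}$. These two events are independent. The first has probability at most $\alpha(F)$. Integrating the exponential density on $\RR_+^{d+1}$ along the diagonal, the second has probability at most $\beta_d (2r)^d \int_0^\infty e^{-u \sqrt{d+1}} du \leq \beta_d (2r)^d$.
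\end{enumerate}
Altogether,
$$ \left( \frac{cr}{\sqrt{d}} \right)^d \leq (3r)^{d+1} + \frac{d^2(d+1)}{n} + \alpha(F) \, \beta_d \, (2r)^d. $$
Let $n \to \infty$, divide by $r^d$ and let $r \to 0$. Since $\beta_d \leq (2\pi e/d)^{d/2}$, we obtain $\alpha(F) \geq (c/\sqrt{8 \pi e})^d$.
\end{proof}

\end{document}
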